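# Sharp curvature and gradient estimates for area-minimizing currents in arbitrary codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the second fundamental form of an area-minimizing integral current in Euclidean space, of any dimension and codimension, is locally in $L^p$ for every $p<2$. The bound depends on the current only through its mass, and the exponent is optimal. We also obtain a uniform version of Almgren's partial regularity theorem, the optimal exponent in his Lipschitz approximation theorem, and the optimal integrability of all derivatives of Dir-minimizing $Q$-valued functions in every dimension.

## 1. Introduction

Throughout, $m\ge2$ and $n\ge1$. We write $\mathbf B_r(X)$ for balls in $\mathbb R^{m+n}$, $B_r(x)$ for balls in $\mathbb R^m$, and $\mathbf C_r=B_r\times\mathbb R^n$.

### Previous results

Almgren proved that an $m$-dimensional area-minimizing integral current is smooth in the interior outside a closed set of dimension at most $m-2$ [Al, DS2, DS3]. This set is now known to be countably $(m-2)$-rectifiable [DMS, KW]. These theorems do not bound the second fundamental form $A$ of the regular part. Neither do the higher-order rectifiability theorems for stationary varifolds [Me, BDF].

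Integral curvature bounds in terms of mass are known when branch points cannot occur. For minimizing hypersurfaces, $A\in L^p$ for $p<7$ (Cheeger–Naber [CN]) and $A$ is in weak $L^7$ (Naber–Valtorta [NV]). For minimizers mod 2 in any codimension, Lihn [Li] recently proved an $L^2$ bound. For integral currents with $m\ge3$ and $n\ge2$, to my knowledge even $A\in L^1_{\rm loc}$ was not known.

For first derivatives, De Lellis and Spadaro [DS2] proved higher integrability with an unspecified exponent, both for Dir-minimizing $Q$-valued functions and for minimizing currents. They deduced Almgren's approximation theorem, again with an unspecified exponent. Spadaro [Sp] found the optimal range $p<2Q/(Q-1)$ for Dir-minimizers when $m=2$.

### New results

**Theorem 1 (curvature estimate).** *Let $T$ be an $m$-dimensional area-minimizing integral current without boundary in $\mathbf B_2$, with $\|T\|(\mathbf B_2)\le\Lambda$. For every $0<p<2$,*
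$$\int_{\mathbf B_1}|A|^p\,d\|T\|\le C(m,n,\Lambda,p).$$
*More generally, $\int_{\mathbf B_1}|\nabla^iA|^{p/(i+1)}\,d\|T\|\le C(m,n,\Lambda,p,i)$ for all $i\ge0$. Moreover:*

*(a) $T$ is a curvature varifold in the sense of Hutchinson [Hu] in all of $\mathbf B_2$, with weak second fundamental form $A$.*

*(b) If such currents $T_k$ converge weakly to $T$, then $|A_k|^p\|T_k\|\rightharpoonup|A|^p\|T\|$ in $\mathbf B_2$.*

**Theorem 2 (uniform partial regularity).** *Let $T$ be as in Theorem 1, and let $\delta>0$, $N\ge2$ and $0<\rho<1$. There are at most $C(m,n,\Lambda,\delta,N)\,\rho^{-(m-2+\delta)}$ balls of radius $\rho$ with the following property.*

*If $X\in\operatorname{spt}T\cap\mathbf B_1$ lies outside these balls, then the component of $\operatorname{spt}T\cap\mathbf B_\rho(X)$ containing $X$ lies within distance $\rho^N$ of a smooth minimal graph. This graph is defined over an $m$-disc of radius $\rho$ centered at $X$, by a function $\varphi$ with $|D\varphi|+\rho|D^2\varphi|\le1$.*

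A *$Q$-current over a ball $B\subset\mathbb R^m$* is an integer rectifiable $m$-current $S$ in $B\times\mathbb R^n$, with finite mass, bounded support and no boundary in this cylinder, whose projection to $\mathbb R^m$ is $Q[\![B]\!]$. With $\vec\pi_0=e_1\wedge\dots\wedge e_m$, its excess measure is
$$\mathbf e_S(U)=\tfrac12\int_{U\times\mathbb R^n}|\vec S-\vec\pi_0|^2\,d\|S\|=\|S\|(U\times\mathbb R^n)-Q|U|.$$

**Theorem 3 (sharp estimates in terms of the excess).** *Let $Q\ge2$, let $T$ be an area-minimizing $Q$-current over $B_1$, and assume $E=\mathbf e_T(B_1)\le1$. The following hold with constants depending only on $m,n,Q$ and the exponent.*

*(i) If $2\le p<\frac{2Q}{Q-1}$, then $\int_{\mathbf C_{1/4}}|\vec T-\vec\pi_0|^p\,d\|T\|\le CE^{p/2}$.*

*(ii) If $1\le p<\frac{2Q}{2Q-1}$, then $\int_{\mathbf C_{1/4}}|A|^p\,d\|T\|\le CE^{p/2}$.*

*(iii) Let $1\le s<\frac Q{Q-1}$, $0<\ell<1$ and $E\le c\ell^2$. There are a $Q$-valued function $f$ on $B_{1/8}$ with $\operatorname{Lip}f\le C\ell$, and a set $K$ over which $T$ is the graph of $f$, such that for all Borel sets $U\subset B_{1/8}$,*
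$$|B_{1/8}\setminus K|\le C(E/\ell^2)^s,\qquad \Big|\mathbf e_T(U)-\tfrac12\int_U|Df|^2\Big|\le C\ell^2(E/\ell^2)^s .$$

Almgren's approximation theorem [DS2, Theorem 2.4] gives Lipschitz constant $CE^\gamma$ and errors $CE^{1+\gamma}$ for some $\gamma>0$. Taking $\ell=E^\gamma$ in (iii), we obtain this for every $\gamma<1/(3Q-1)$.

**Theorem 4 (Dir-minimizers).** *Let $Q\ge2$ and let $u:B_1\to\mathcal A_Q(\mathbb R^n)$ be Dir-minimizing. For every integer $l\ge1$ and every $0<p<\frac{2Q}{lQ-1}$,*
$$\int_{B_{1/4}}|D^lu|^p\le C(m,n,Q,l,p)\Big(\int_{B_1}|Du|^2\Big)^{p/2}.$$
*Here $D^lu$ is computed on the regular set of $u$.*

For $n\ge2$ all these exponents are optimal (Section 8). The paper does not decide whether each individual current has $A\in L^2_{\rm loc}$, although no bound in terms of mass can hold at that exponent.

### Method

Near a plane of multiplicity $Q\ge2$ there is no $\varepsilon$-regularity theorem, and mass does not control the amount of branching. We therefore weight each ball by a power of its excess relative to a *smooth minimal graph*.

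After a blow-up, we absorb the average of the sheets into this graph. Where the sheets of the limit separate, the multiplicity drops. The set where they do not separate can be covered by balls of arbitrarily small total weight. Iterating gives a summable tree of approximations, without constructing a center manifold. Almgren's dimension bound is used as a known result.

Comparison with minimal graphs in place of planes appears in Brena–De Lellis–Franceschini [BDF], under a hypothesis of almost constant density. Iterating a covering obtained by compactness is in the spirit of Han–Hardt–Lin [HHL]. Step 1 of Proposition 6 adapts the harmonic approximation argument of [DS2].

## 2. Results used

We use the monotonicity formula, the constancy theorem, slicing, the isoperimetric inequality and the compactness theorem for minimizers [Si]. When minimizers converge, their mass measures and supports converge locally. Restrictions of minimizers to Borel sets are minimizing. We also use Almgren's bound $\dim\operatorname{Sing}T\le m-2$.

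The metric of $\mathcal A_Q=\mathcal A_Q(\mathbb R^n)$ is denoted by $\mathcal G$. A Lipschitz $Q$-valued function $f$ has a graph $\mathbf G_f$, which is a $Q$-current. Taylor expansion gives, for bounded Lipschitz constant,
$$\Big|\mathbf e_{\mathbf G_f}(U)-\tfrac12\int_U|Df|^2\Big|\le C\int_U|Df|^4. \tag{2.1}$$
We write $y+\varepsilon v$ for $\sum_i[\![y+\varepsilon v_i]\!]$. Facts (F1)–(F3) require no minimality.

**(F1) Lipschitz approximation** [DS2, Proposition 3.2]. Let $S$ be a $Q$-current over $B_1$, let $0<\delta<1$, and assume $\mathbf e_S(B_1)\le c\delta$. Let $K\subset B_{3/4}$ be the set where the non-centered maximal function of $\mathbf e_S$ is less than $\delta$. There is $f:B_{3/4}\to\mathcal A_Q$ with $\operatorname{Lip}f\le C\delta^{1/2}$ and $\mathbf G_f=S$ over $K$. Also $|B_{3/4}\setminus K|\le C\mathbf e_S(B_1)/\delta$.

**(F2) BV estimate** [DS2, Proposition 3.3]. Let $S(x)$ be the slice of $S$ over $x$, regarded as a $0$-current in $\mathbb R^n$. For $\psi\in C_c^\infty(\mathbb R^n)$, the function $\Phi(x)=S(x)(\psi)$ is BV, and
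$$|D\Phi|(U)^2\le C\|D\psi\|_\infty^2\,\mathbf e_S(U)\,\|S\|(U\times\mathbb R^n).$$

**(F3) Concentration compactness** [DS2, Proposition 4.3]. Let $u_k$ be $Q$-valued maps on a ball with bounded Dirichlet energies. Along a subsequence there are $Q_j$-valued $W^{1,2}$ maps $v^1,\dots,v^J$, with $\sum Q_j=Q$, and vectors $z_k^j$ such that $|z_k^i-z_k^j|\to\infty$ for $i\ne j$ and $\mathcal G\big(u_k,\sum_j(z_k^j+v^j)\big)\to0$ in $L^2$. If $U$ is open and $|N_k|\to0$, then
$$\liminf_k\int_{U\setminus N_k}|Du_k|^2\ge\sum_j\int_U|Dv^j|^2 .$$

**(F4) Dir-minimizers** [DS1, Chapter 3]. They satisfy interior Hölder estimates in terms of their energy, with exponent $1/Q$ if $m=2$. There is $\alpha\in(0,1/4)$ such that those with at most $Q$ values satisfy
$$\int_{B_\theta}|Dv|^2\le C\theta^{m-2+4\alpha}\int_{B_{1/2}}|Dv|^2\qquad(\theta\le\tfrac12).$$
Weak limits of minimizers are minimizers, with local convergence of the energy. The average of a minimizer is harmonic, and subtracting a harmonic function from all values preserves minimality. The singular set has dimension at most $m-2$.

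**(F5) Frequency** [DS1, Chapter 3]. Let $w\not\equiv Q[\![0]\!]$ be Dir-minimizing on a ball, with zero average. The set $\Delta=\{w=Q[\![0]\!]\}$ has dimension at most $m-2$. Each $x\in\Delta$ has a frequency $I(x)>0$, the limit at radius zero of Almgren's monotone frequency function. For small $r$,
$$\int_{B_r(x)}|Dw|^2\le C_x\,r^{m-2+2I(x)}.$$
Tangent maps at $x$ are nonzero $I(x)$-homogeneous minimizers with zero average. By Almgren's stratification [Al, Wh, FMS], the points of $\Delta$ at which no tangent map is invariant along an $(m-2)$-plane form a set of dimension at most $m-3$. This set is empty if $m=2$.

**(F6) Minimal graphs.** Put $F(P)=\sqrt{\det(\mathrm{Id}+P^{\mathsf T}P)}$. A *solution* is a smooth map $\varphi$ with $\operatorname{div}DF(D\varphi)=0$. For a ball $B$ of radius $r$, set
$$[\varphi]_B=\sup_B|D\varphi|+r\sup_B|D^2\varphi|.$$
This quantity does not increase when the ball is made smaller. There is $\eta_0=\eta_0(m,n)\in(0,1/10)$ such that solutions on $B_r$ with $[\varphi],[\psi]\le\eta_0$ satisfy
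$$r^{l-1}\sup_{B_{4r/5}}|D^l(\varphi-\psi)|\le C_l\Big(r^{-m}\int_{B_r}|D\varphi-D\psi|^2\Big)^{1/2}\qquad(l\ge1). \tag{2.2}$$
These are the usual interior estimates for the linear elliptic system solved by $\varphi-\psi$.

## 3. Blow-up relative to a minimal graph

A **cell** of multiplicity $Q$ and radius $r$ is a triple $c=(T,B,\varphi)$. Here $B=B_r(x)$, $T$ is an area-minimizing $Q$-current over $B$, and $\varphi$ is a solution on $B$ with $[\varphi]_B\le\eta_0$.

Let $T^\varphi$ be the image of $T$ under the shear $(x,y)\mapsto(x,y-\varphi(x))$. It is again a $Q$-current. Define
$$E(c)=r^{-m}\mathbf e_{T^\varphi}(B),\qquad \operatorname{core}(c)=\operatorname{spt}T\cap\big(\overline B_{r/4}(x)\times\mathbb R^n\big).$$
Let $\vec\pi_\varphi(x)$ be the unit tangent $m$-vector of the graph of $\varphi$. The shear and its action on unit $m$-vectors are uniformly bi-Lipschitz. Hence
$$E(c)\asymp r^{-m}\int|\vec T-\vec\pi_\varphi|^2\,d\|T\|,\qquad \mathbf M(T)\le C(Q+E(c))r^m. \tag{3.1}$$

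The next inequality has no additive error. This allows the excess to be arbitrarily small compared with the curvature of the reference graph.

**Lemma 5.** *Let $(T,B,\varphi)$ be a cell with $[\varphi]_B\le\eta$, where $\eta$ is small, and let $S=T^\varphi$. Let $K\subset B$ be compact, and let $Z$ be an integer rectifiable cycle with compact support in $K\times\mathbb R^n$. Then*
$$\mathbf e_S(K)\le(1+C\eta)\,\mathbf e_{S+Z}(K).$$

*Proof.* For a matrix $P$, let $L_P$ be the map induced on $m$-vectors by $(x,y)\mapsto(x,y+Px)$. With $dx=dx^1\wedge\dots\wedge dx^m$, put
$$\omega_P=F(P)\,dx+\sum_{i,\beta}\frac{\partial F}{\partial P_i^\beta}(P)\,dy^\beta\wedge\iota_{e_i}dx,\qquad H_P(\zeta)=|L_P\zeta|-\omega_P(\zeta).$$
On $\zeta=\bigwedge_i(e_i+Re_i)$, the value of $H_P$ is $F(P+R)-F(P)-DF(P)R$. So, as a function on the oriented Grassmannian, $H_P$ vanishes at $\vec\pi_0$ together with its differential. It is smooth in $(P,\zeta)$, and $H_0(\zeta)=\frac12|\zeta-\vec\pi_0|^2$. Therefore
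$$\big|H_P(\zeta)-\tfrac12|\zeta-\vec\pi_0|^2\big|\le C|P|\,|\zeta-\vec\pi_0|^2 \tag{3.2}$$
for all unit simple $\zeta$ and all $|P|\le1$.

The minimal surface system says exactly that the form $\omega_{D\varphi(x)}$ is closed. It is therefore exact in the cylinder, so $Z(\omega_{D\varphi})=0$.

The mass of the inverse shear of a current $S'$ is $\int|L_{D\varphi}\vec S'|\,d\|S'\|$. Minimality of $T$ thus gives
$$\int H_{D\varphi}(\vec S)\,d\|S\|\le\int H_{D\varphi}(\overrightarrow{S+Z})\,d\|S+Z\|.$$
Cancel the common part outside $K\times\mathbb R^n$ and apply (3.2). ∎

**Proposition 6.** *Let $c_k=(T_k,B_1,\varphi_k)$ be cells of multiplicity $Q$. Assume $[\varphi_k]\to0$ and $E(c_k)=O(\varepsilon_k^2)$, where $0<\varepsilon_k\to0$. Put $S_k=T_k^{\varphi_k}$.*

*Along a subsequence there are locally Dir-minimizing $Q_j$-valued maps $v^1,\dots,v^J$ on $B_{3/4}$, with $\sum Q_j=Q$, and vectors $y_k^j$ with $|y_k^i-y_k^j|/\varepsilon_k\to\infty$ for $i\ne j$, such that the following hold for $V_k=\sum_j(y_k^j+\varepsilon_kv^j)$.*

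*(a) The slices $S_k(x)$ belong to $\mathcal A_Q$ outside sets of measure $o(1)$, and $\varepsilon_k^{-1}\mathcal G(S_k(x),V_k(x))\to0$ in measure on $B_{3/4}$.*

*(b) $\varepsilon_k^{-2}\mathbf e_{S_k}\rightharpoonup\frac12\sum_j|Dv^j|^2dx$ in $B_{3/4}$.*

*(c) For each $s<3/4$,*
$$\sup\{\operatorname{dist}(y,\operatorname{spt}V_k(x)):(x,y)\in\operatorname{spt}S_k,\ |x|\le s\}=o(\varepsilon_k).$$

*Proof.* **Step 1: (a), (b) and minimality.** Apply (F1) with $\delta=\varepsilon_k^{1/m}$ to obtain $f_k$ and $K_k$. By (F1) and (2.1),
$$\operatorname{Lip}f_k\to0,\qquad\int|Df_k|^2\le C\varepsilon_k^2,\qquad\|S_k-\mathbf G_{f_k}\|(\mathbf C_{3/4})\le C\varepsilon_k^{2-1/m}.$$
Applying (F3) to $f_k/\varepsilon_k$ gives $v^j$ and $y_k^j$ with $\|\mathcal G(f_k,V_k)\|_{L^2}=o(\varepsilon_k)$. This proves (a).

Let $\mu$ and $\nu$ be subsequential limits of $\varepsilon_k^{-2}\mathbf e_{S_k}$ and $\varepsilon_k^{-2}|Df_k|^2dx$. By (2.1) on $K_k$ and (F3),
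$$\mu\ge\tfrac12\sum_j|Dv^j|^2dx. \tag{3.3}$$
Fix $s<3/4$ with $\nu(\partial B_s)=0$, and let $w^j\in W^{1,2}(B_{3/4})$ agree with $v^j$ outside $B_s$. We claim that
$$\mu(B_s)\le\tfrac12\sum_j\int_{B_s}|Dw^j|^2. \tag{3.4}$$
Together with (3.3), this proves both (b) and the local minimality of each $v^j$.

Fix a small $\tau>0$ and put $\Omega=B_{s+2\tau}\setminus B_s$. By Lipschitz approximation of Sobolev maps [DS1, Proposition 4.4], choose Lipschitz maps $g^j$ with
$$\|\mathcal G(g^j,w^j)\|_{L^2}\le\tau^2,\qquad \big\||Dg^j|-|Dw^j|\big\|_{L^2}\le\tau.$$
Put $g_k=\sum_j(y_k^j+\varepsilon_kg^j)$. Then $\|\mathcal G(f_k,g_k)\|_{L^2(\Omega)}\le(C\tau^2+o(1))\varepsilon_k$. Since the Lipschitz constants of $f_k$ and $g_k$ tend to zero, also $\sup_\Omega\mathcal G(f_k,g_k)\to0$.

Let $\boldsymbol\xi$ be Almgren's bi-Lipschitz embedding of $\mathcal A_Q$ in a Euclidean space, and $\boldsymbol\rho$ a Lipschitz retraction onto its image [DS1, Theorem 2.1]. Take a cutoff $\chi$ equal to $1$ on $B_s$ and $0$ outside $B_{s+\tau}$, with $|D\chi|\le2/\tau$. Set
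$$h_k=\boldsymbol\xi^{-1}\circ\boldsymbol\rho\big(\chi\,\boldsymbol\xi(g_k)+(1-\chi)\,\boldsymbol\xi(f_k)\big).$$
Then $\operatorname{Lip}h_k\to0$, and
$$\limsup_k\varepsilon_k^{-2}\int_{B_{s+2\tau}}|Dh_k|^2\le\sum_j\int_{B_s}|Dg^j|^2+C\Big(\nu(\overline\Omega)+\sum_j\int_\Omega|Dg^j|^2+\tau^2\Big). \tag{3.5}$$

By slicing, choose $t_k\in(s+\tau,s+2\tau)$ such that $\|S_k\|(\partial\mathbf C_{t_k})=0$ and the cycle $\partial\big((S_k-\mathbf G_{f_k})\llcorner\mathbf C_{t_k}\big)$ has mass at most $C\tau^{-1}\varepsilon_k^{2-1/m}$. By the isoperimetric inequality, this cycle bounds a current $R_k$ in $\overline{\mathbf C}_{t_k}$ with
$$\mathbf M(R_k)\le C_\tau\,\varepsilon_k^{(2m-1)/(m-1)}=o(\varepsilon_k^2).$$
Now $(\mathbf G_{h_k}-S_k)\llcorner\mathbf C_{t_k}+R_k$ is a cycle. Lemma 5 gives
$$\mathbf e_{S_k}(B_s)\le(1+o(1))\big(\mathbf e_{\mathbf G_{h_k}}(B_{t_k})+2\mathbf M(R_k)\big).$$
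Use (2.1) and (3.5), let $k\to\infty$, and then let $\tau\to0$. This proves (3.4).

**Step 2: decay of the excess.** Choose $\theta<1/2$ with $C\theta^{4\alpha}<\theta^{2\alpha}$, where $C$ and $\alpha$ are as in (F4). Every cell $c=(T,B_r(x),\varphi)$ of multiplicity $Q$ with $[\varphi]$ and $E(c)$ small enough satisfies
$$\mathbf e_{T^\varphi}(B_{\theta r}(x))\le\theta^{m-2+2\alpha}\,\mathbf e_{T^\varphi}(B_r(x)).$$
Otherwise Step 1, applied to a rescaled sequence of counterexamples with $\varepsilon_k^2=E(c_k)$, would contradict (F4).

Return to the given sequence and put $\rho_k=\varepsilon_k^{2/(2-\alpha)}$, so that $\rho_k=o(\varepsilon_k)$. For large $k$, iterating the decay gives
$$\mathbf e_{S_k}(B_r(x))\le C\varepsilon_k^2r^{m-2+2\alpha}\qquad(x\in B_{3/4},\ \rho_k\le r\le\tfrac14). \tag{3.6}$$
The smallness condition persists during the iteration, because $\varepsilon_k^2r^{2\alpha-2}\le\rho_k^\alpha\to0$ in this range.

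**Step 3: proof of (c).** Suppose that, along a subsequence, $(x_k,y_k)\in\operatorname{spt}S_k$, $|x_k|\le s$, and $\operatorname{dist}(y_k,\operatorname{spt}V_k(x_k))\ge4d\varepsilon_k$ for some $d>0$.

Choose smooth functions $0\le\psi_k\le1$ on $\mathbb R^n$, equal to $1$ where $|y-y_k|\le d\varepsilon_k$ and to $0$ where $|y-y_k|\ge2d\varepsilon_k$, with $|D\psi_k|\le2/(d\varepsilon_k)$. Let $b_k(r)$ be the average of $\Phi_k(x)=S_k(x)(\psi_k)$ over $B_r(x_k)$.

Since $\rho_k=o(\varepsilon_k)$, the monotonicity formula for $T_k$ and (3.6) give
$$\int_{B_{\rho_k}(x_k)}\Phi_k\ge\|S_k\|\big(\mathbf B_{\rho_k}(x_k,y_k)\big)-\mathbf e_{S_k}(B_{\rho_k}(x_k))\ge c\rho_k^m .$$
Thus $b_k(\rho_k)\ge c_0>0$. By (F2), (3.6) and the Poincaré inequality,
$$|b_k(r)-b_k(r')|\le Cr^{1-m}|D\Phi_k|(B_r(x_k))\le Cr^\alpha/d$$
whenever $\rho_k\le r\le1/4$ and $r/2\le r'\le r$. Summing over dyadic scales, we get $b_k(r)\ge c_0/2$ for every small fixed $r$ and all large $k$.

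On the other hand, the $v^j$ are continuous. So if $r$ is small, (a) shows that $\Phi_k$ vanishes on $B_r(x_k)$ outside a set $N_k$ with $|N_k|\to0$. Since
$$\int_{N_k}|\Phi_k|\le Q|N_k|+\mathbf e_{S_k}(B_1)\to0,$$
we obtain $b_k(r)\to0$. This is a contradiction. ∎

**Corollary 7.** *There are $\eta_1>0$ and $C$, depending on $m,n,Q$, with the following property. Let $c=(T,B_r(x),\varphi)$ be a cell of multiplicity at most $Q$, with $[\varphi]\le\eta_1$ and $E(c)\le\varepsilon^2$ for some $0<\varepsilon\le\eta_1$. Then each connected subset of $\operatorname{spt}T\cap(B_{r/2}(x)\times\mathbb R^n)$ lies within vertical distance $C\varepsilon r$ of a vertical translate of the graph of $\varphi$.*

*Proof.* Otherwise, rescale counterexamples with $\eta_1=1/k$ and $C=k$ to $B_1$. By (c), each connected subset of $\operatorname{spt}S_k\cap\mathbf C_{1/2}$ has heights within $O(\varepsilon_k)$ of a single $y_k^j$. This is a contradiction. ∎

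## 4. A weighted covering of the points of full multiplicity

Call a pair $(a,\sigma)$ **admissible for $Q$** if
$$a\ge0,\qquad\sigma>0,\qquad a+\sigma\Big(1-\frac1Q\Big)<2.$$
Such a pair is also admissible for every smaller multiplicity.

**Lemma 8.** *Let $(a,\sigma)$ be admissible for $Q$. Let $w$ be a locally Dir-minimizing $Q$-valued map with zero average on a ball $B$. Let $K\subset\Delta=\{w=Q[\![0]\!]\}$ be compact, and let $\kappa>0$. There are finitely many balls $B_{r_i}(x_i)\Subset B$ such that the balls $B_{r_i/4}(x_i)$ cover $K$ and*
$$\sum_ir_i^{m-a}\Big(r_i^{-m}\int_{B_{r_i}(x_i)}|Dw|^2\Big)^{\sigma/2}<\kappa .$$

*Proof.* If $w\equiv Q[\![0]\!]$, any cover works. Otherwise $Q\ge2$, and we put $\Delta'=\{x\in\Delta:I(x)<1/Q\}$.

A tangent map invariant along an $(m-2)$-plane restricts to a nonzero homogeneous minimizer on $\mathbb R^2$ [DS1, Lemma 3.24]. Its degree is at least $1/Q$ by (F4). So (F5) gives $\dim\Delta'\le m-3$, and $\Delta'=\emptyset$ if $m=2$.

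We claim that $\Delta'=\emptyset$ also if $Q=2$. If not, consider all nonzero homogeneous $2$-valued minimizers with zero average and degree in $(0,1/2)$. Choose one, $w_0$, whose subspace $L$ of invariant directions has maximal dimension. As above, $\dim L\le m-3$.

If $w_0$ vanished at a point $x\notin L$, a tangent map there would be invariant along $L+\mathbb Rx$. By monotonicity of the frequency, its degree would not exceed that of $w_0$. This contradicts maximality.

Hence $w_0=[\![h]\!]+[\![-h]\!]$ on the simply connected set $\mathbb R^m\setminus L$, with $h$ harmonic. Since $h$ is locally bounded, it extends harmonically across $L$. This is impossible for a degree in $(0,1/2)$, and the claim follows.

By (F5), for $x\in\Delta$ and small $r$, the summand belonging to $B_r(x)$ is at most $C_xr^{m-a-\sigma(1-I(x))}$. There are two cases.

- On $\Delta\setminus\Delta'$, the exponent is at least $m-a-\sigma(1-1/Q)>m-2$.
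- If $\Delta'\neq\emptyset$, then $Q\ge3$, so $a+\sigma\le\frac32(a+\frac23\sigma)<3$. On $\Delta'$ the exponent is thus at least $m-a-\sigma>m-3$.

So $\Delta$ is a countable union of sets $\Delta_j$ for which there are $s_j,M_j>0$ such that $\mathcal H^{s_j}(\Delta_j)=0$ and the summand is at most $M_jr^{s_j}$ for $x\in\Delta_j$ and $r<1/M_j$. Cover $K\cap\Delta_j$ by small balls $B_{r/4}(x)$ centered on it, so that the corresponding summands total less than $2^{-j}\kappa$. Then take a finite subcover of $K$. ∎

## 5. Subdivision of cells

Fix $(a,\sigma)$ admissible for $Q$. The **weight** of a cell $c$ of radius $r_c$ is
$$W(c)=r_c^{\,m-a}E(c)^{\sigma/2}.$$
A **piece** of $T$ over a ball $B'$ is the restriction of $T$ to a relatively open and closed subset of $\operatorname{spt}T\cap(B'\times\mathbb R^n)$.

**Lemma 9.** *For every $\kappa>0$ there are $\eta>0$ and $C_1\ge1$ with the following property. Let $c=(T,B_r(x),\varphi)$ be a cell of multiplicity $q\le Q$ with $[\varphi]\le\eta$ and $E(c)\le\eta^2$. Then there is a solution $\varphi'$ on $B_{5r/8}(x)$ with*
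$$[\varphi'-\varphi]_{B_{5r/8}(x)}\le C_1E(c)^{1/2}, \tag{5.1}$$
*and there are at most $C_1$ cells $c_i=(T_i,B^i,\varphi')$, called the children of $c$, such that:*

1. *$B^i\subset B_{r/2}(x)$ has radius at least $r/C_1$, and $T_i$ is a piece of $T$ of multiplicity $1\le q_i\le q$;*
2. *the cores of the children cover the core of $c$;*
3. *$\sum_{q_i=q}W(c_i)\le\kappa W(c)$ and $\sum_{q_i<q}W(c_i)\le C_1W(c)$.*

*Proof.* Rescale so that the ball is $B_1$. Fix a finite "standard family" of balls of radius $1/8$, centered in $\overline B_{1/4}$, whose concentric balls of radius $1/32$ cover $\overline B_{1/4}$. If $E(c)=0$, take $\varphi'=\varphi$ and restrict $T$ over these balls.

If the lemma fails, there are counterexamples $c_k$ for $\eta=1/k$ and $C_1=k$, of a fixed multiplicity $q$ and with $\varepsilon_k=E(c_k)^{1/2}>0$. Apply Proposition 6. We construct children for large $k$ with constants independent of $k$, which is a contradiction.

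*Case $J\ge2$.* By (c), $S_k$ splits over $B_{1/2}$ into $J$ separated pieces. By the constancy theorem and (a), their multiplicities are $Q_j<q$. The current $T_k$ splits in the same way. Take $\varphi'_k=\varphi_k$ and restrict these pieces over the standard family. Each resulting cell has excess $O(\varepsilon_k^2)$, so properties 1–3 hold.

*Case $J=1$.* After vertical translations of $\varphi_k$ and $T_k$, assume $\varphi_k(0)=0$ and $y_k^1=0$. Let $h$ be the average of $v^1$, which is harmonic, and put $w=v^1-h$.

Consider the map
$$\psi\mapsto\big(\operatorname{div}DF(D\psi),\ \psi|_{\partial B_{5/8}}\big)$$
from $C^{2,1/2}(\overline B_{5/8})$ to $C^{0,1/2}(\overline B_{5/8})\times C^{2,1/2}(\partial B_{5/8})$. It is smooth, and its differential at $0$ is the isomorphism given by the Laplacian and the trace. By (2.2), $\varphi_k\to0$ in $C^{2,1/2}(\overline B_{5/8})$. The inverse function theorem therefore gives solutions $\varphi_k'$ with boundary values $\varphi_k+\varepsilon_kh$ and
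$$\varphi_k'=\varphi_k+\varepsilon_kh+o(\varepsilon_k)\quad\text{in }C^{2,1/2}(\overline B_{5/8}).$$
This gives (5.1).

By (3.1), the current $S_k'=T_k^{\varphi_k'}$ has excess $O(\varepsilon_k^2)$ over $B_{1/2}$. Apply Proposition 6 again, rescaled to this ball. The slices of $S_k'$, divided by $\varepsilon_k$, converge in measure to $w$. So there is again only one group, and (a)–(c) hold for $S_k'$ on $B_{3/8}$ with $V_k=\varepsilon_kw$.

Apply Lemma 8 in $B_{3/8}$ to $K=\{w=q[\![0]\!]\}\cap\overline B_{1/4}$. Restrict $T_k$ over the resulting balls to obtain children of multiplicity $q$. By (b), their total weight is at most $\kappa\varepsilon_k^\sigma=\kappa W(c_k)$ for large $k$.

At any other point $x_0\in\overline B_{1/4}$, the value $w(x_0)$ contains at least two distinct points. On a small ball around $x_0$, the values of $w$ stay in well separated neighborhoods of these points. By (c), $S_k'$ and hence $T_k$ split over this ball into corresponding pieces. By the constancy theorem and (a), their multiplicities are those of the points of $w(x_0)$, so they lie between $1$ and $q-1$.

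Finitely many such balls, independent of $k$, complete the cover required in property 2. Take the pieces over them as the remaining children. Each has excess $O(\varepsilon_k^2)$, so their total weight is $O(W(c_k))$. ∎

We now iterate. Take $\kappa=2^{-\sigma-2}$ in Lemma 9. Decrease $\eta$ so that $(2+C_1)\eta\le\min\{\eta_0,\eta_1\}$, and put $\varepsilon_*=\eta/(1+2C_1)$.

A **root** is a cell $c_0$ of multiplicity at most $Q$ with $[\varphi]\le\varepsilon_*$ and $E(c_0)^{1/2}\le\varepsilon_*$. Put $\mathcal F_0=\{c_0\}$. Call $c\in\mathcal F_j$ **active** if $E(c)^{1/2}\le2^{-j}\varepsilon_*$, and **stopped** otherwise. Let $\mathcal F_{j+1}$ consist of the children of the active cells of $\mathcal F_j$.

By (5.1), every cell so obtained has $[\varphi]\le\varepsilon_*+2C_1\varepsilon_*=\eta$. So Lemma 9 applies to every active cell.

Let $\Gamma(c_0)$ be the set of regular points in $\operatorname{core}(c_0)$ that lie in the core of no stopped cell.

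**Proposition 10.** *Let $c_0=(T,B_1,\varphi_0)$ be a root.*

*(i) We have*
$$\sum_{c\in\mathcal F_j}W(c)\le C2^{-j(1+\sigma)}W(c_0),\qquad\sum_{c\text{ stopped}}r_c^{\,m-a}\le CW(c_0).$$

*(ii) Each cell $c$ of the tree has mass at most $Cr_c^m$. Its core is covered by at most $C$ balls of radius $r_c/8$ centered on it.*

*(iii) Near each $X=(x,y)\in\Gamma(c_0)$, the current $T$ is a positive multiple of the graph of a solution $f_X$ with $|Df_X(x)|\le\eta$. If $l\ge1$, $p\ge\sigma$ and $(l-1)p\le a$, then*
$$\int_{\Gamma(c_0)}|D^l(f_X-\varphi_0)(x)|^p\,d\|T\|(X)\le CW(c_0).$$

*The constants depend only on $m,n,Q,a,\sigma$, and in (iii) also on $l,p$.*

*Proof.* (i) Put $\lambda=C_1/\kappa$. For an active cell $c$ of multiplicity $q$, Lemma 9 gives
$$\sum_i\lambda^{q_i}W(c_i)\le(\kappa\lambda^q+C_1\lambda^{q-1})W(c)=2^{-1-\sigma}\lambda^qW(c).$$
Iterating proves the first bound. A stopped cell in $\mathcal F_j$ has $r_c^{m-a}\le\varepsilon_*^{-\sigma}2^{j\sigma}W(c)$. Summing over $j$ proves the second.

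(ii) The mass bound for active cells follows from (3.1). A stopped cell has at most the mass of its parent, which is active and has comparable radius. The covering statement follows from the lower mass bound in the monotonicity formula.

(iii) Given $X\in\Gamma(c_0)$, choose an infinite chain $c_0,c_1,\dots$ of active cells whose cores contain $X$, each a child of the previous one. Write $c_j=(T_j,B^j,\varphi_j)$, with radius $r_j$ and excess $E_j$. Then $r_j\to0$ and $E_j\to0$.

Since $T_j$ is a piece of $T$ and $X$ is regular, for large $j$ the current $T_j$ contains the smooth disc $T\llcorner\mathbf B_{r_j/2}(X)$. By (3.1), $\vec T(X)$ is then a limit of positively oriented planes of slope at most $\eta$. This gives $f=f_X$.

For large $j$ we have $[f]_{B^j}\le2\eta$. The graph of $f$ over $B^j$ is connected, so it is part of $T_j$. Hence $r_j^{-m}\int_{B^j}|Df-D\varphi_j|^2\le CE_j$, and (2.2) gives
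$$|D^l(f-\varphi_j)(x)|\le Cr_j^{1-l}E_j^{1/2}.$$
By (5.1) and (2.2), the same bound holds for $|D^l(\varphi_{j+1}-\varphi_j)(x)|$ for every $j$. Telescoping, we obtain
$$|D^l(f_X-\varphi_0)(x)|\le C\sum_{j\ge0}G_j(X),\qquad G_j=\max_{c\in\mathcal F_j\text{ active}}r_c^{1-l}E(c)^{1/2}\,\mathbf 1_{\operatorname{core}(c)}.$$
Active cells have $r_c\le1$ and $E(c)\le1$. So (i) and (ii) give
$$\int G_j^p\,d\|T\|\le C\sum_{c\in\mathcal F_j\text{ active}}r_c^{m-(l-1)p}E(c)^{p/2}\le C2^{-j}W(c_0).$$
Sum over $j$, using Minkowski's inequality if $p\ge1$ and the subadditivity of $t\mapsto t^p$ if $p<1$. ∎

## 6. Proofs of Theorems 1 and 2

In this section $a,\sigma>0$ and $a+\sigma<2$, so $(a,\sigma)$ is admissible for every multiplicity. Cells may be taken in rotated and translated coordinates.

**Lemma 11.** *Let $T$ be as in Theorem 1, let $Q=\lceil\Lambda/|B_1|\rceil$, and let $\beta>0$. There is $C=C(m,n,\Lambda,a,\sigma,\beta)$ such that $\operatorname{spt}T\cap\overline{\mathbf B}_1$ is covered by at most $C$ subsets of $\mathbf B_{3/2}$ of the following kind. Each is either a ball, or the core of a root whose current is a piece of $T$. All radii lie in $[1/C,1/8]$, and*
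$$\sum_{\rm balls}r^{m-a}+\sum_{\rm roots}W(c)\le\beta.$$

*Proof.* Otherwise take counterexamples $T_k$ with $C=k$, converging to a minimizer $T_\infty$. Since $m-a>m-2$, Almgren's theorem lets us cover $\operatorname{Sing}T_\infty\cap\overline{\mathbf B}_1$ by finitely many small open balls with $\sum r^{m-a}\le\beta/2$.

At a regular point of $T_\infty$ in $\overline{\mathbf B}_1$, choose coordinates centered there and adapted to the oriented tangent plane. For small $r$, the current $T_\infty$ equals $q[\![\operatorname{graph}\varphi]\!]$ in $\{|x|<2r,\ |y|<2r\}$, with $[\varphi]\le\varepsilon_*$ and $|\varphi|\le r/4$. By monotonicity, $q\le Q$.

For large $k$, the restriction of $T_k$ to $\{|x|<r,\ |y|<r\}$ is supported in $\{|y|\le r/2\}$. It is therefore a piece of $T_k$. It is a $q$-current by the constancy theorem and weak convergence.

Since $|\vec T_k-\vec\pi_\varphi|^2=2-2\langle\vec T_k,\vec\pi_\varphi\rangle$, the convergence of currents and masses shows, by (3.1), that its excess relative to $\varphi$ tends to zero. So for large $k$ it defines a root, whose weight tends to zero.

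Finitely many of the open boxes $\{|x|<r/4,\ |y|<r\}$, together with the balls above, cover $\operatorname{spt}T_\infty\cap\overline{\mathbf B}_1$. They then cover $\operatorname{spt}T_k\cap\overline{\mathbf B}_1$ for large $k$. This is a contradiction. ∎

### The global tree

Let $T$ be as in Theorem 1. We build a tree whose nodes are balls and cells. The core of a ball is the intersection of its closure with $\operatorname{spt}T$. Start with a fixed finite cover of $\mathbf B_1$ by balls of radius $1/4$ centered in $\mathbf B_1$. Children are defined as follows.

- For a ball, take the balls and roots given by the rescaled Lemma 11, with $4^m\Lambda$ in place of $\Lambda$.
- For an active cell, take its children from Section 5. Generations are counted from its own root.
- For a stopped cell, take the balls of Proposition 10(ii).

The double of each ball lies in the double of each ancestor ball, and hence in $\mathbf B_{3/2}$. Monotonicity gives $\|T\|(\mathbf B_{2r}(X))\le4^m\Lambda r^m$ for every ball $\mathbf B_r(X)$ of the tree. So Lemma 11 always applies with the same constants.

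Every node has at most $C$ children, and their cores cover its core. The ratio of a child's radius to its parent's lies in $[1/C,1/2]$.

Call a ball a *successor* of its nearest ancestor ball. By Lemma 11 and Proposition 10, the successors of a ball of radius $r$ satisfy
$$\sum r_i^{m-a}\le C_2\beta r^{m-a},$$
with $C_2$ independent of $\beta$. Choose $\beta=1/(2C_2)$. Summing the geometric series and using Proposition 10(i), we obtain
$$\sum_{\text{all balls}}r^{m-a}+\sum_{\text{all cells}}r_c^{\,m-a}E(c)^{\sigma/2}\le C(m,n,\Lambda,a,\sigma). \tag{6.1}$$

### Proof of Theorem 1

Take $a=p$ and $0<\sigma\le p/(i+1)$ with $p+\sigma<2$.

By (6.1) and the mass bound, $\|T\|$-almost every $X\in\mathbf B_1$ is regular and lies in the cores of only finitely many balls. Choose a smallest such ball. Then $X$ lies in the core of none of its successors. Hence $X\in\Gamma(c)$ for one of the roots $c$ among its children.

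On a graph of bounded slope, $\nabla^iA$ is a sum of products of derivatives $D^{l_s}f$, with $l_s\ge2$ and $\sum_s(l_s-1)=i+1$, and with bounded coefficients. Hence
$$|\nabla^iA|^{p/(i+1)}\le C\sum_{l=2}^{i+2}|D^lf|^{p/(l-1)}.$$
By (2.2), the reference function of a root $c$ satisfies $|D^l\varphi|\le Cr_c^{1-l}$ on the core. Apply the rescaled Proposition 10(iii) with the exponents $p/(l-1)$. We get
$$\int_{\Gamma(c)}|\nabla^iA|^{p/(i+1)}\,d\|T\|\le Cr_c^{m-p}.$$
Each ball has at most $C$ roots among its children, so the sum of the right-hand sides over all roots is bounded by (6.1). This proves the estimates. By translation and scaling, they hold on every compact subset of $\mathbf B_2$.

*(a)* Let $P$ be the tangent projection of $T$. Since the mean curvature vanishes, Hutchinson's identity reads
$$\int\nabla^T\big[\phi(X,P(X))\big]\,d\|T\|=0$$
for compactly supported $C^1$ functions $\phi$, with the derivative of $P$ expressed through $A$. By the divergence theorem it holds when $\phi$ vanishes near $\operatorname{Sing}T$.

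Since $\mathcal H^{m-1}(\operatorname{Sing}T)=0$ and mass ratios are locally bounded, there are cutoffs $0\le\chi_j\le1$ that vanish near the relevant compact part of $\operatorname{Sing}T$, tend to $1$ almost everywhere, and satisfy $\int|D\chi_j|\,d\|T\|\to0$. Apply the identity to $\chi_j\phi$. As $A\in L^1_{\rm loc}$, we can pass to the limit.

*(b)* The uniform bound for an exponent in $(p,2)$ makes $|A_k|^p$ locally uniformly integrable. In particular, any limit of the measures $|A_k|^p\|T_k\|$ is absolutely continuous with respect to $\|T\|$. It therefore suffices to identify the limit near regular points of $T$.

Near such a point, the proof of Lemma 11 provides roots $c_k$ with $E(c_k)\to0$ whose reference graph $\varphi$ is that of $T$. By Proposition 10 with $a=1$ and $\sigma=1/2$, the stopped cores have total mass $o(1)$, and $D^l(f_X-\varphi)\to0$ in $L^1(\Gamma(c_k))$ for $l=1,2$. Thus $|A_k|(x,y)-|A|(x,\varphi(x))\to0$ in $\|T_k\|$-measure on the core. Uniform integrability and $\|T_k\|\rightharpoonup\|T\|$ finish the proof. ∎

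### Proof of Theorem 2

Choose $a,\sigma>0$ with $a+\sigma<2$ and $2-a+N\sigma\le\delta$. We may assume that $\rho$ is small, since otherwise we can cover all of $\mathbf B_1$.

For $X\in\operatorname{spt}T\cap\mathbf B_1$, follow a chain of nodes whose cores contain $X$, and select the last one of radius at least $4\rho$. Its radius is at most $C\rho$.

Call a selected node *bad* if it is a ball, or a cell with $E(c)^{1/2}>\rho^N$. By (6.1), there are at most $C\rho^{a-m-N\sigma}\le C\rho^{-(m-2+\delta)}$ bad nodes. The core of each is covered by $C$ balls of radius $\rho$. These are the exceptional balls.

If $X$ lies outside them, its selected node is a cell $(T',B_r(x),\varphi)$ with $E^{1/2}\le\rho^N$. We have $\mathbf B_\rho(X)\subset B_{r/2}(x)\times\mathbb R^n$. Since $T'$ is a piece of $T$, its support contains the component of $\operatorname{spt}T\cap\mathbf B_\rho(X)$ through $X$.

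By Corollary 7, this component lies within $C\rho^{N+1}\le\rho^N$ of the vertical translate of the graph of $\varphi$ that passes through $X$. ∎

## 7. Proofs of Theorems 3 and 4

### Proof of Theorem 3

*(i)* The pair $(a,\sigma)=(0,p)$ is admissible for $Q$. If $E>\varepsilon_*^2$, the estimate is trivial. Otherwise $c_0=(T,B_1,0)$ is a root of weight $E^{p/2}$.

Proposition 10(iii) with $l=1$ bounds the integral over $\Gamma(c_0)$. The integrand is bounded, and the stopped cores have total mass at most $C\sum r_c^m\le CE^{p/2}$.

*(ii)* The pair $(a,\sigma)=(p,p)$ is admissible for $Q$. If $E>\varepsilon_*^2$, cover $\operatorname{spt}T\cap\mathbf C_{1/4}$ by boundedly many balls of radius $1/8$ and apply Theorem 1.

Otherwise Proposition 10(iii) with $l=2$ bounds the integral over $\Gamma(c_0)$. By Proposition 10(ii) and Theorem 1, each stopped core contributes at most $Cr_c^{m-p}$. By Proposition 10(i), these contributions total at most $CE^{p/2}$.

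*(iii)* Take $f$ and $K$ from (F1) with $\delta=\ell^2$. Let $\mathbf e'$ be the part of $\mathbf e_T$ over $B_{1/4}$ contributed by the points where $|\vec T-\vec\pi_0|^2>\delta/(2Q+2)$. By (i) with $p=2s$,
$$\mathbf e'(B_{1/4})\le C\delta^{1-s}E^s.$$
For $U\subset B_{1/4}$ we have $\mathbf e_T(U)\le\mathbf e'(U)+\frac{\delta}{4Q+4}\big(Q|U|+\mathbf e_T(U)\big)$. Therefore
$$\mathbf e_T(U)\le2\mathbf e'(U)+\tfrac\delta2|U|. \tag{7.1}$$

Each point of $B_{1/8}\setminus K$ lies in a ball $B$ with $\mathbf e_T(B)>\frac34\delta|B|$. Since $E\le c\delta$, this ball lies in $B_{1/4}$ if $c$ is small. Then (7.1) gives $\mathbf e'(B)\ge\delta|B|/8$. Vitali's covering lemma now yields
$$|B_{1/8}\setminus K|\le C\delta^{-s}E^s.$$

On $B_{1/8}\setminus K$, both the excess and the Dirichlet energy are at most $C\delta^{1-s}E^s$, by (7.1) and the Lipschitz bound. On $K\cap B_{1/8}$, by (2.1), part (i) and $s<2$, their difference is bounded by
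$$C\int_{K\cap B_{1/8}}|Df|^4\le C\delta^{2-s}\int_{K\cap B_{1/8}}|Df|^{2s}\le C\delta^{2-s}E^s.\qquad∎$$

### Proof of Theorem 4

We apply Section 5 to *linear cells* $(u,B,\varphi)$, where $u$ is Dir-minimizing on $B$, $\varphi$ is harmonic, and
$$E=\tfrac12r^{-m}\int_B\sum_i|Du_i-D\varphi|^2.$$
Cores and pieces are defined using the graph of $u$. Take $a=(l-1)p$ and $\sigma=p$. This pair is admissible exactly when $p<2Q/(lQ-1)$.

Proposition 6 holds for linear cells, with no smallness assumption. Indeed, by (F4) the maps $(u_k-\varphi_k)/\varepsilon_k$ are minimizing and uniformly Hölder on $B_{3/4}$. Along a subsequence, group their values at $0$ according to whether the mutual distances stay bounded. The maps split accordingly. After translation, each group converges uniformly to a minimizer, with local convergence of the energy.

The proof of Lemma 9 now applies with $\varphi_k'=\varphi_k+\varepsilon_kh$, again with no smallness assumption. Start from $c_0=(u,B_1,0)$ and subdivide every cell, without stopping. As in Proposition 10(i),
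$$\sum_{c\in\mathcal F_j}W(c)\le C2^{-j}W(c_0).$$

Let $x\in B_{1/4}$ be a regular point and $f$ a local harmonic branch of $u$. Telescoping along a chain of cells whose cores contain $(x,f(x))$ gives $|D^lf(x)|\le C\sum_jG_j(x)$. Here $G_j(x)$ is the maximum of $r_c^{1-l}E(c)^{1/2}$ over the cells $c\in\mathcal F_j$ whose balls contain $x$.

By our choice of $a$ and $\sigma$, we have $\int G_j^p\le C\sum_{c\in\mathcal F_j}W(c)$. Summing over $j$ as before proves the theorem. ∎

## 8. Sharpness

Let $n\ge2$. Complex curves in $\mathbb C^2$, multiplied by $\mathbb R^{m-2}$, are area-minimizing.

**Theorem 1.** Consider the smooth curves $w^2=\varepsilon^2(z^d-2^{-d})$. For each $d$ and small enough $\varepsilon$, their mass in $\mathbf B_2$ is bounded independently of $d$.

Put $t=\varepsilon^2d\,2^{1-d}$. Near each of the $d$ zeros of $z^d-2^{-d}$, the curve rescaled by $1/t$ converges, as $\varepsilon\to0$, to a rotated copy of $w^2=z$. So $|A|\ge c/t$ on a set of mass at least $c\,d\,t^2$. Since $d$ is arbitrary, mass does not control even the weak $L^2$ norm of $A$.

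For $p>2$, integrability itself can fail. The curve $w^q=z^{q+1}$ has $|A|\asymp|z|^{1/q-1}$ near $0$, which is not in $L^p$ when $p\ge2q/(q-1)$.

**Theorem 2.** The error $\rho^N$ cannot be replaced by zero. Let $P$ be a polynomial whose zeros are $\rho/2$-dense in the unit disc. For small $\varepsilon$, the curve $w(w-\varepsilon P(z))=0$ has uniformly bounded mass, and it is singular at every zero of $P$.

**Theorem 3.** For $w^Q=\varepsilon^Qz$ we have $E\asymp\varepsilon^2$. On the region $|z|\ge\varepsilon^{Q/(Q-1)}$,
$$|\vec T-\vec\pi_0|\asymp\varepsilon|z|^{1/Q-1},\qquad|A|\asymp\varepsilon|z|^{1/Q-2}.$$
So (i) and (ii) fail at their endpoint exponents, by a factor $\log(1/\varepsilon)$.

The slope exceeds $C\ell$ on a set of measure comparable to $(E/\ell^2)^{Q/(Q-1)}$, and $K$ can meet this set only in a null set. So (iii) fails for $s>Q/(Q-1)$, and Almgren's approximation theorem fails for $\gamma>1/(3Q-1)$.

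**Theorem 4.** The map $u=\sum_{w^Q=z}[\![w]\!]$, extended trivially to $\mathbb R^m$, is Dir-minimizing [Al, Sp]. It has $|D^lu|\asymp|z|^{1/Q-l}$, which is not in $L^{2Q/(lQ-1)}$.
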